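\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sK}{\mathscr K}
\newcommand{\sW}{\mathscr W}
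\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\wt}{\mathfrak w}
\newcommand{\FS}{\omega_{\mathrm{FS}}}

\begin{document}
\title{Prescribed scalar curvature of Gauduchon and balanced metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a compact complex manifold $X$ of dimension $n\geq2$, the
Aeppli class of every Gauduchon metric contains a Gauduchon metric of constant
Chern scalar curvature. For $n\geq3$ the same is true of balanced metrics and
their Bott--Chern classes. We also show that $K_X$ fails to be pseudo-effective
exactly when every smooth function which is positive somewhere is the Chern
scalar curvature of a Gauduchon metric. The method yields balanced metrics with
prescribed Chern--Ricci form as well, and so proves the Calabi--Yau conjecture
for balanced metrics.
\end{abstract}

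\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

This paper is about the functions that occur as Chern scalar curvatures of
special Hermitian metrics. Throughout, $X$ is a compact connected complex
manifold of dimension $n\geq2$, and $s(\omega)$ is the Chern scalar curvature of
a Hermitian metric $\omega$.

Let $\sW$ be the set of Gauduchon metrics on $X$, and let
$\sF(\omega)=\int_Xs(\omega)\,\omega^n$. Yang \cite[Theorem~1.1]{Yang} proved
that
\begin{equation}\label{yang}
\sF(\sW)=
\begin{cases}
\R&\text{if neither $K_X$ nor $K_X^{-1}$ is pseudo-effective,}\\
\R^{>0}&\text{if $K_X^{-1}$ is pseudo-effective but not unitary flat,}\\
\R^{<0}&\text{if $K_X$ is pseudo-effective but not unitary flat,}\\
\{0\}&\text{if $K_X$ is unitary flat.}
\end{cases}
\end{equation}
By a conformal change he deduced that a Hermitian metric with $s>0$ (resp.\
$s<0$) exists precisely when $K_X$ (resp.\ $K_X^{-1}$) is not pseudo-effective.
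That change destroys the Gauduchon condition and controls only the sign of $s$.
Angella--Calamai--Spotti \cite{ACS} found a metric with constant $s$ in every
conformal class of nonpositive Gauduchon degree, and nonconstant functions were
prescribed in conformal classes by Fusi \cite{Fusi} and Yu \cite{Yu1,Yu2}. In
positive degree the conformal approach fails: Chen--Wang \cite{CW} recently
found a conformal class with no metric of constant $s$. Outside the K\"ahler
setting there are constructions on special manifolds, such as the Hermitian
metrics of Koca--Lejmi \cite{KL} on ruled surfaces and the balanced metrics of
Fusi--Giusti \cite{FG} on blow-ups of Chern--Ricci flat balanced orbifolds.

Our first result replaces the total scalar curvature in \eqref{yang} by the map
$s:\sW\to C^\infty(X,\R)$ itself. It is a Gauduchon counterpart of the
Kazdan--Warner classification in Riemannian geometry \cite{KW2}.

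\begin{theorem}\label{table}
The constant functions in $s(\sW)$ are exactly the elements of $\sF(\sW)$.
Moreover:
\begin{enumerate}
\item $s(\sW)=C^\infty(X,\R)$ if and only if neither $K_X$ nor $K_X^{-1}$ is
pseudo-effective;
\item $s(\sW)=\{f\in C^\infty(X,\R):\max f>0\}$ if and only if $K_X^{-1}$ is
pseudo-effective but not unitary flat;
\item $s(\sW)$ contains every smooth $f\leq0$ except $f\equiv0$, and does not
contain $0$, if and only if $K_X$ is pseudo-effective but not unitary flat;
\item $0$ is the only constant in $s(\sW)$ if and only if $K_X$ is unitary flat.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{scalar}
The following are equivalent:
\begin{enumerate}
\item $K_X$ is not pseudo-effective;
\item $X$ has a Gauduchon metric with $s\equiv1$;
\item every smooth function which is positive somewhere lies in $s(\sW)$.
\end{enumerate}
Likewise, $K_X^{-1}$ is not pseudo-effective if and only if $X$ has a Gauduchon
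metric with $s\equiv-1$.
\end{corollary}

\begin{remark}
In cases (3) and (4) of Theorem \ref{table} we do not determine all of
$s(\sW)$. The mirror image of (2) is false, because a pseudo-effective canonical
bundle gives a further obstruction (Proposition \ref{obstruction}).
\end{remark}

These statements come from a result in a fixed cohomology class. We treat two
settings at once:
\begin{enumerate}
\item[(G)] $\omega_0$ is Gauduchon, and its \emph{class} consists of the metrics
$\omega$ with $[\omega^{n-1}]=[\omega_0^{n-1}]$ in
$H^{n-1,n-1}_{\mathrm A}(X,\R)$;
\item[(B)] $n\geq3$, $\omega_0$ is balanced, and its \emph{class} consists of
the metrics $\omega$ with $[\omega^{n-1}]=[\omega_0^{n-1}]$ in
$H^{n-1,n-1}_{\mathrm{BC}}(X,\R)$.
\end{enumerate}
All metrics in the class are Gauduchon, respectively balanced, and they have the
same total scalar curvature.

\begin{theorem}\label{main}
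In both settings, the class of $\omega_0$ contains a smooth metric of constant
Chern scalar curvature. More precisely, let $f\in C^\infty(X,\R)$ and assume one
of the following:
\begin{enumerate}
\item $\sF(\omega_0)>0$ and $\max f>0$;
\item $\sF(\omega_0)<0$, $f\leq0$ and $f\not\equiv0$;
\item $\sF(\omega_0)=0$ and $f\equiv0$.
\end{enumerate}
Then for every sufficiently large $\lambda>0$ the class contains a smooth metric
$\omega$ with $s(\omega)=\lambda f$.
\end{theorem}

\noindent The condition on $f$ in (1) is necessary, and so is the restriction
$n\geq3$ in (B); see Example \ref{blowup}.

Chiose--R\u asdeaconu--\c Suvaina \cite{CRS} characterized uniruled Moishezon
manifolds by the existence of a balanced metric with positive total scalar
curvature. Yang conjectured a characterization by K\"ahler metrics
\cite[Conjecture~4.7]{Yang}, which Sha--Wang \cite{SW} disproved in every
dimension $n\geq3$. With balanced metrics, even the pointwise version holds.

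\begin{corollary}\label{uniruled}
A compact K\"ahler manifold of dimension $n\geq3$ is uniruled if and only if it
has a balanced metric with $s\equiv1$.
\end{corollary}

The analytic basis of Theorem \ref{main} also solves a volume form problem.

\begin{theorem}\label{volume}
Let $n\geq3$, let $\omega_0$ be any Hermitian metric on $X$, and let $\Omega$ be
a smooth volume form with $\Omega<\omega_0^n$ everywhere. Then there are a
smooth real $(n-2,n-2)$-form $\xi$ and a Hermitian metric $\omega$ such that
\[
\omega^{n-1}=\omega_0^{n-1}+\ddb\xi,\qquad \omega^n=\Omega.
\]
In particular, if $\omega_0$ is balanced, then every representative of
$c_1^{\mathrm{BC}}(X)$ is the Chern--Ricci form of a balanced metric in the
class of $\omega_0$.
\end{theorem}

\noindent When $c_1^{\mathrm{BC}}(X)=0$, this proves the Calabi--Yau conjecture
for balanced metrics \cite[Conjecture~4.1]{To}, whose case $n=2$ is Yau's
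theorem. The equation was introduced by Fu--Wang--Wu \cite{FWW}, who constructed
solutions of small volume on tori. It was solved, with $\Omega$ multiplied by a
suitable constant, on K\"ahler manifolds by Tosatti--Weinkove \cite{TW} and in
the presence of an astheno-K\"ahler metric by Sz\'ekelyhidi--Tosatti--Weinkove
\cite{STW}. The latter paper also settles the Gauduchon version on all compact
complex manifolds. Our proof does not use these results.

Here is the idea. We first treat the form $\Psi=\omega^{n-1}$ and the volume
form $\mu=\omega^n$ as independent unknowns and solve
\begin{equation}\label{relaxed}
n\Ric(\mu)\wedge\Psi=f\mu .
\end{equation}
We then lower the volume form of $\Psi$ to $\mu$ by fast oscillations. These are
modeled on Nash's spirals \cite{Nash} and Gromov's convex integration \cite{Gr};
see \cite{ART} for a related approach to Riemannian scalar curvature. An
elliptic correction and a fixed point argument make the solution exact and
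smooth. When $\sF(\omega_0)>0$, equation \eqref{relaxed} with fixed $\Psi$ is of
the same kind as the conformal equation, which can have no solution. We solve it
by gluing many small Fubini--Study bubbles into both $\Psi$ and $\mu$. Gluing
constructions for scalar curvature appear in \cite{AP,FG}, where the manifold is
blown up. Here it stays fixed.

\section{Preliminaries}

\subsection{Curvatures and $(n-1,n-1)$-forms}
Fix a Hermitian metric $\alpha$, which is used to define all norms. The map
$\omega\mapsto\Psi=\omega^{n-1}$ is a bijection from Hermitian metrics to
positive $(n-1,n-1)$-forms \cite{Mi}. The metric is \emph{Gauduchon} if
$\p\bp\Psi=0$ and \emph{balanced} if $d\Psi=0$. For a volume form $\Omega$ we
write $\rho=\Ric(\Omega)=-\ddb\log\Omega$ and set
\[
V(\Psi)=\log\frac{\omega^n}{\Omega},\qquad
L_\Psi w=\frac{n\ddb w\wedge\Psi}{\Omega},\qquad
R(\Psi)=\frac{n\rho\wedge\Psi}{\Omega}.
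\]
The class $c_1^{\mathrm{BC}}(X)$ is that of $\rho$. Since
$\Ric(\omega)=\rho-\ddb V(\Psi)$, we have
\begin{equation}\label{scal}
s(\omega)e^u=R(\Psi)-L_\Psi u,\qquad u=V(\Psi).
\end{equation}
If $e_1,\dots,e_n$ is an $\omega$-unitary coframe, define $(n-1,n-1)$-forms
$\Psi^{j\bar l}$ by
$\sq e_a\wedge\bar e_b\wedge\Psi^{j\bar l}=\delta_{aj}\delta_{bl}\,\omega^n/n$.
Then $\Psi=\sum\Psi^{j\bar j}$, and for a positive Hermitian matrix $H$,
\begin{equation}\label{det}
V\Big(\sum H_{j\bar l}\Psi^{j\bar l}\Big)=V(\Psi)+\frac{\log\det H}{n-1},
\qquad dV_\Psi(E)=\frac n{n-1}\,\frac{\omega\wedge E}{\omega^n}.
\end{equation}
If $\Psi$ is continuous and $\p\bp\Psi=0$ as a current, then for $w\in C^2(X)$
and $\chi\in C^2(\R)$,
\begin{equation}\label{energy}
-\int_X\chi'(w)\,L_\Psi w\;\Omega
=n\int_X\chi''(w)\,\sq\p w\wedge\bp w\wedge\Psi .
\end{equation}
For a smooth Gauduchon metric, the equation $L_\Psi w=G$ is solvable exactly
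when $\int_XG\,\Omega=0$ \cite{Ga}.

\subsection{Aeppli and Bott--Chern classes}
Put
\[
\sD=\{\bp\gamma+\p\bar\gamma\}\ \text{ in setting (G)},\qquad
\sD=\{\ddb\xi\}\ \text{ in setting (B)},
\]
where $\gamma$ runs over smooth $(n-1,n-2)$-forms and $\xi$ over smooth real
$(n-2,n-2)$-forms. The class of $\omega_0$ corresponds to the positive forms in
$\omega_0^{n-1}+\sD$. Note that $\ddb\xi=\bp\gamma+\p\bar\gamma$ for
$\gamma=-\frac{\sq}2\p\xi$. We write $\|\Xi\|_{-1}$ for the infimum of
$\sup|\gamma|$ over all $C^1$ forms $\gamma$ with $\Xi=\bp\gamma+\p\bar\gamma$.

\begin{lemma}\label{local}
Let $\Theta_i$ be smooth real $(n-1,n-1)$-forms on a ball in $\C^n$ which tend
to $0$ in $C^\infty_{\mathrm{loc}}$. If $\p\bp\Theta_i=0$, then
$\Theta_i=\bp\gamma_i+\p\bar\gamma_i$ with $\gamma_i\to0$ in
$C^\infty_{\mathrm{loc}}$. If $d\Theta_i=0$, then $\Theta_i=\ddb\xi_i$ with
$\xi_i$ real and $\xi_i\to0$ in $C^\infty_{\mathrm{loc}}$.
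\end{lemma}

\begin{proof}
By the Poincar\'e and Dolbeault lemmas, the Aeppli and Bott--Chern groups of a
ball vanish in this bidegree. Now apply the open mapping theorem for Fr\'echet
spaces.
\end{proof}

\begin{lemma}\label{division}
Let $\varpi$ be a smooth closed nondegenerate real $(1,1)$-form on an open
subset $W$ of a coordinate chart. Let $\Theta$ be a smooth real
$(n-1,n-1)$-form with compact support in $W$. There is $E\in\sD$, supported in
$\operatorname{supp}\Theta$, with
\[
\varpi\wedge E=\ddb\Theta,\qquad
|E|\leq C\big(1+\|\varpi\|_{C^2}+\|\varpi^{-1}\|_{C^0}\big)^C\|\Theta\|_{C^2}.
\]
Here the norms are Euclidean, they are taken on $\operatorname{supp}\Theta$, and
$C=C(n)$.
\end{lemma}

\begin{proof}
By the Lefschetz decomposition for $\varpi$, the operator $\varpi\wedge\cdot$
has a right inverse on forms of degree greater than $n$. This inverse is real,
has bidegree $(-1,-1)$, and is polynomial in $\varpi$ and $\varpi^{-1}$. If
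$n\geq3$, solve $\varpi\wedge\xi=\Theta$ and take $E=\ddb\xi$. If $n=2$, solve
$\varpi\wedge\gamma=-\frac{\sq}2\p\Theta$ and take $E=\bp\gamma+\p\bar\gamma$.
\end{proof}

\subsection{Two elliptic estimates}

\begin{lemma}\label{W2p}
Given $p>2n$ and an ellipticity constant, there is $\tau>0$ with the following
property. Let $a_0$ be a continuous field of leading coefficients on $X$ with
this ellipticity constant. Let $\cL$ be a second order operator whose leading
coefficients are continuous and within $\tau$ of $a_0$, whose other coefficients
are bounded by $A'$, and whose zeroth order coefficient is at most $-1$. Then
$\|w\|_{W^{2,p}}\leq B\|\cL w\|_{C^0}$ for $w\in C^2(X)$, where $B$ depends only
on $p$, $a_0$ and $A'$.
\end{lemma}

\begin{proof}
The proof of \cite[Theorem~9.11]{GT} requires only that the leading coefficients
oscillate by less than a constant, determined by $n$, $p$ and the ellipticity,
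on balls of some fixed radius. This holds here with a radius determined by
$a_0$. Hence $\|w\|_{W^{2,p}}\leq C(\|\cL w\|_{L^p}+\|w\|_{L^p})$. The maximum
principle gives $\|w\|_{C^0}\leq\|\cL w\|_{C^0}$.
\end{proof}

\begin{lemma}\label{stamp}
Let $\Psi\geq A^{-1}\alpha^{n-1}$ be continuous with $\p\bp\Psi=0$, and let
$p>2n$. If $w\in C^2(X)$ satisfies $(w-L_\Psi w)\Omega=G\Omega+dF$ as currents,
with $G$ and the $(2n-1)$-form $F$ continuous, then
$\|w\|_{C^0}\leq\|G\|_{C^0}+C\|F\|_{L^p}$. The constant $C$ depends on $\Psi$
only through $A$.
\end{lemma}

\begin{proof}
This is Stampacchia's argument. For $\kappa\geq\|G\|_{C^0}$, test the equation
with $y=(w-\kappa)_+$. By approximation, \eqref{energy} holds for
$\chi(w)=\frac12(w-\kappa)_+^2$. We get
$\|y\|_{W^{1,2}}\leq C\|F\|_{L^p}\,m(\kappa)^{1/2-1/p}$, where $m(\kappa)$ is
the volume of $\{w>\kappa\}$. By the Sobolev inequality, for $\kappa'>\kappa$,
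\[
(\kappa'-\kappa)\,m(\kappa')^{\frac12-\frac1{2n}}
\leq C\|F\|_{L^p}\,m(\kappa)^{\frac12-\frac1p}.
\]
Since $p>2n$, the usual iteration shows that $m$ vanishes at
$\|G\|_{C^0}+C\|F\|_{L^p}$. The same argument applies to $-w$.
\end{proof}

\section{Metrics with prescribed volume form}\label{sec-volume}

In this section $\sD$ is either of the two spaces above, and the positive forms
need not be closed in any sense. Fix charts $U_1,\dots,U_m$ and functions
$0\leq\chi_i\in C_c^\infty(U_i)$ with $\sum\chi_i^2=1$. Put
\[
p=16n(m+1).
\]
The first lemma lowers $V$ by a given positive function, up to a small error.

\begin{lemma}\label{spiral}
Fix $A\geq1$, $0<\vartheta_0\leq\vartheta_1$ and constants $A_0,A_1,\dots$, and
put $\bar a=(1-e^{-n\vartheta_1})^{1/2}$. Let $k$ be large in terms of these
data. To each smooth form $\Psi$ and smooth function $\vartheta$ with
\[
A^{-1}\alpha^{n-1}\leq\Psi\leq A\alpha^{n-1},\quad
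\vartheta_0\leq\vartheta\leq\vartheta_1,\quad
\|\Psi\|_{C^l}+\|\vartheta\|_{C^l}\leq A_lk^l\ \ (l\geq0),
\]
one can assign $\hat\Psi\in\Psi+\sD$, continuously in the $C^\infty$ topology,
so that
\begin{gather*}
(1-\bar a)^m\Psi\leq\hat\Psi\leq(1+\bar a)^m\Psi,\qquad
\|\hat\Psi\|_{C^1}\leq Ck^{m+1},\\
\|V(\hat\Psi)-V(\Psi)+\vartheta\|_{C^0}+\|\hat\Psi-\Psi\|_{-1}\leq Ck^{-1}.
\end{gather*}
The constant $C$ depends only on the fixed data.
\end{lemma}

\begin{proof}
Let $k_i=k^{i+1}$ and $a_i=(1-e^{-(n-1)\chi_i^2\vartheta})^{1/2}$. The function
$a_i$ is smooth, being $\chi_i\sqrt\vartheta$ times a smooth function of
$\chi_i^2\vartheta$. It is at most $(1-e^{-(n-1)\vartheta_1})^{1/2}<\bar a$.
Starting from $\Psi_0=\Psi$, we construct uniformly positive forms
$\Psi_i=\Psi_{i-1}+E_i$ with $\|\Psi_i\|_{C^l}\leq C_lk_i^l$ for all $l$.

On $U_i$, apply the Gram--Schmidt process to $dz^1,\dots,dz^n$ for the metric
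corresponding to $\Psi_{i-1}$. This gives a unitary coframe with $e_1$
proportional to $dz^1$. Put $\theta=z^1+\bar z^1$. If $n\geq3$, the form
$Y=\Psi_{i-1}^{2\bar3}$ can be written as $\sq dz^1\wedge d\bar z^1\wedge\sigma$,
and we set
\[
E_i=\ddb\xi,\qquad
\xi=-2k_i^{-2}\operatorname{Re}\big(a_ie^{\sq k_i\theta}\sigma\big).
\]
If $n=2$, the form $Y=\Psi_{i-1}^{1\bar2}$ can be written as
$d\bar z^1\wedge\sigma$, and we set
\[
E_i=\bp\gamma+\p\bar\gamma,\qquad
\gamma=(\sq k_i)^{-1}a_ie^{\sq k_i\theta}\sigma .
\]
In both cases $\sigma$ is a smooth function of the point and of the value of
$\Psi_{i-1}$ there. Thus $\|a_i\sigma\|_{C^l}\leq C_lk_{i-1}^l$. It follows that
$\|E_i\|_{C^l}\leq C_lk_i^l$, that $\|E_i\|_{-1}\leq Ck_i^{-1}$, and that
\[
E_i=a_i\big(e^{\sq k_i\theta}Y+e^{-\sq k_i\theta}\bar Y\big)+O(k_{i-1}/k_i).
\]
So, up to an error $O(k^{-1})$, the matrix of $\Psi_i$ in the basis
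$\Psi_{i-1}^{j\bar l}$ has eigenvalues $1+a_i,\,1-a_i,\,1,\dots,1$. For large
$k$ we obtain $(1-\bar a)\Psi_{i-1}\leq\Psi_i\leq(1+\bar a)\Psi_{i-1}$. By
\eqref{det},
\[
V(\Psi_i)=V(\Psi_{i-1})-\chi_i^2\vartheta+O(k^{-1}).
\]
Take $\hat\Psi=\Psi_m$.
\end{proof}

Let $P\varphi=\ddb(\varphi\,\alpha^{n-2})$. Denote by $\sK(r,M)$ the set of
functions $v$ with $|v|\leq r$ and Lipschitz constant at most $M$. It is a
compact convex subset of $C^0(X)$, and on it the $C^0$ and $C^{1/2}$ topologies
agree. The next proposition improves the error in Lemma \ref{spiral} from $C^0$
to $C^1$, uniformly in parameters. The order of the constants is important: $A$
does not depend on $\eta$, and $B$ does not depend on $M$.

\begin{proposition}\label{family}
Let $\Psi_0$ be a smooth positive form with $V(\Psi_0)>0$, and let
$\sE\subset\sD$ be a finite dimensional subspace. There are $r_0>0$ and
$A\geq1$ with the following property. For every $\eta\in(0,1)$ there is $B>0$
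such that, for every $M>0$, there is a continuous map
\[
\{E\in\sE:\|E\|_{C^0}\leq r_0\}\times\sK(r_0,M)\ni(E,v)\longmapsto\Psi\in C^{1/2}
\]
satisfying
\begin{enumerate}
\item[(a)] $A^{-1}\alpha^{n-1}\leq\Psi\leq A\alpha^{n-1}$, and
$\Psi=\hat\Psi+P\varphi$ with $\hat\Psi\in\Psi_0+\sD$ smooth and
$\varphi\in C^{2,1/2}$;
\item[(b)] $\|V(\Psi)-v\|_{C^1}\leq\eta$ and $\|\Psi-\Psi_0-E\|_{-1}\leq\eta$;
\item[(c)] $\|w\|_{W^{2,p}}\leq B\|w-L_\Psi w\|_{C^0}$ for all $w\in C^2(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use Lemma \ref{spiral} twice. Let $0<\eps\leq\frac12\min V(\Psi_0)$; its
value will be fixed below. Applying the lemma to $\Psi_0$ and
$\vartheta=V(\Psi_0)-\eps$, we find a smooth $\Psi'\in\Psi_0+\sD$ with
\[
4A^{-1}\alpha^{n-1}\leq\Psi'\leq\tfrac14A\alpha^{n-1},\qquad
|V(\Psi')-\eps|\leq\eps/4,\qquad\|\Psi'-\Psi_0\|_{-1}\leq\eta/2 .
\]
Here $A$ is independent of $\eps$ and $\eta$, because
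$\vartheta\leq\max V(\Psi_0)$. Choose $r_0\leq\eps/8$, depending only on $\eps$
and $A$, so that $|V(\Psi'+E)-V(\Psi')|\leq\eps/8$ whenever
$\|E\|_{C^0}\leq r_0$.

Let $v_k$ be the mollification of $v\in\sK(r_0,M)$ at scale $k^{-1}$, defined
with a fixed partition of unity. Then $|v_k-v|\leq Ck^{-1}$ and
$\|v_k\|_{C^l}\leq C_lk^l$. For large $k$, the function
$\vartheta=V(\Psi'+E)-v_k$ takes values in $[\eps/4,2\eps]$. Applying Lemma
\ref{spiral} to $\Psi'+E$ and this $\vartheta$ gives $\hat\Psi=\hat\Psi(E,v)$
with
\begin{equation}\label{hat}
\begin{gathered}
|\hat\Psi-\Psi'|\leq C_0\sqrt\eps,\qquad
\|\hat\Psi\|_{C^1}\leq C\ell^{-1},\quad\text{where }\ell=k^{-(m+1)},\\
\|V(\hat\Psi)-v\|_{C^0}+\|\hat\Psi-\Psi'-E\|_{-1}\leq Ck^{-1}.
\end{gathered}
\end{equation}
The constant $C_0$ is independent of $\eps$ and $\eta$. The constants $C$ are
independent of $k$, $E$ and $v$.

Consider $\cL\varphi=dV_{\hat\Psi}(P\varphi)-\Lambda\varphi$. By \eqref{det},
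this is an elliptic operator. Its ellipticity and its coefficients are
controlled by $A$ when $\eps$ is small. Choose the constant $\Lambda$, depending
only on $A$, so that the zeroth order coefficient is at most $-1$. Then
$\cL:C^{2,1/2}\to C^{1/2}$ is invertible.

We now fix $\eps$, independently of $\eta$. We take it so small that every form
within $2C_0\sqrt\eps$ of $\Psi'$ satisfies the inequalities in (a), and that
Lemma \ref{W2p} applies both to $\cL$ and to $L_\Psi-1$ for every continuous
$\Psi$ within this distance of $\Psi'$. The reference coefficients $a_0$ are
those given by $\Psi'$. This determines $B$, independently of $M$ and $k$.

Define
\[
\|G\|_*=\|G\|_{C^0}+\ell^{1/2}[G]_{C^{1/2}},\qquad
\|\varphi\|_{2,*}=\|\varphi\|_*+\|\nabla\varphi\|_*+\|\nabla^2\varphi\|_* .
\]
The norm $\|\cdot\|_*$ is submultiplicative, and $\|\hat\Psi\|_*\leq C$.

\smallskip
\noindent\emph{Claim 1.} $\|\varphi\|_{2,*}\leq Ck^{1/8}\|\cL\varphi\|_*$.

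By Lemma \ref{W2p} and the Sobolev embedding for $p>4n$,
\[
\|\varphi\|_{C^{1,1/2}}\leq C\|\varphi\|_{W^{2,p}}\leq C\|\cL\varphi\|_{C^0}.
\]
Hence the second order part of $\cL\varphi$ has $\|\cdot\|_*$ norm at most
$C\|\cL\varphi\|_*$. On any coordinate ball of radius $2\ell$, the Poincar\'e
inequality gives an affine function $\varphi_0$ with
$\|\varphi-\varphi_0\|_{L^p}\leq C\ell^2\|\varphi\|_{W^{2,p}}$. Dilate this ball
to radius $2$. Then $\ell^{-2}(\varphi-\varphi_0)$ has $L^p$ norm at most
$C\ell^{-2n/p}\|\varphi\|_{W^{2,p}}$, and by \eqref{hat} the coefficients become
uniformly Lipschitz. Since $\ell^{-2n/p}=k^{1/8}$, the interior Schauder
estimate proves the claim.

\smallskip
\noindent\emph{Claim 2.} For large $k$, the equation
$V(\hat\Psi+P\varphi)=v+\Lambda\varphi$ has a unique solution with
$\|\varphi\|_{2,*}\leq k^{-1/4}$. It depends continuously on $(E,v)$.

The error $e=V(\hat\Psi)-v$ is $O(k^{-1})$ and has Lipschitz constant
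$O(\ell^{-1})$. Interpolation gives $\|e\|_*\leq Ck^{-1/2}$. The equation reads
$\varphi=-\cL^{-1}(e+Q(\varphi))$, where
\[
Q(\varphi)=V(\hat\Psi+P\varphi)-V(\hat\Psi)-dV_{\hat\Psi}(P\varphi).
\]
On the ball $\|\varphi\|_{2,*}\leq k^{-1/4}$, Taylor's formula gives
$\|Q(\varphi)-Q(\varphi')\|_*\leq Ck^{-1/4}\|\varphi-\varphi'\|_{2,*}$. By
Claim 1, the map $\varphi\mapsto-\cL^{-1}(e+Q(\varphi))$ sends this ball into
the ball of radius $Ck^{-3/8}$, and it has Lipschitz constant at most
$Ck^{-1/8}$. For large $k$ it is a uniform contraction depending continuously on
$(E,v)$. The claim follows.

\smallskip
Put $\Psi=\hat\Psi+P\varphi$. We have $V(\Psi)-v=\Lambda\varphi$, and
$\|P\varphi\|_{C^0}+\|P\varphi\|_{-1}\leq Ck^{-1/4}$. So (a), (b) and (c) hold
for large $k$.
\end{proof}

In (a), the equation $V(\hat\Psi+P\varphi)=u$ is an elliptic equation for
$\varphi\in C^{2,1/2}$, and $\hat\Psi$ is smooth. Difference quotients and
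Schauder estimates therefore give
\begin{equation}\label{reg}
V(\Psi)\in C^{l,1/2}\ \Longrightarrow\ \varphi\in C^{l+2,1/2}
\ \text{ and }\ \Psi\in C^{l,1/2}.
\end{equation}

\medskip
\noindent\emph{The proof of Theorem \ref{volume}.}
Apply Proposition \ref{family} with $\sD=\{\ddb\xi\}$, $\Psi_0=\omega_0^{n-1}$,
$\sE=0$, $\eta<\min(r_0,1)$ and $M=1$. By (b), the continuous map
$v\mapsto v-V(\Psi(0,v))$ sends $\sK(r_0,1)$ into itself. It has a fixed point
by Schauder's theorem. There $V(\Psi)=0$, and $\varphi$ is smooth by
\eqref{reg}. This proves the first assertion. Every representative of
$c_1^{\mathrm{BC}}(X)$ equals $\Ric(\Omega)$ for some $\Omega$, and multiplying
$\Omega$ by a small constant makes $\Omega<\omega_0^n$. This proves the
second. \qed

\section{Scalar curvature of Gauduchon and balanced metrics}

From now on we are in setting (G) or (B). In the following proposition,
$\cN(u)$ denotes either $fe^u$ for a smooth function $f$, or the constant
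function $\int_Xu\,\Omega$.

\begin{proposition}\label{exact}
Let $\Psi_0$ be a smooth positive form in $\omega_0^{n-1}+\sD$ with
$V(\Psi_0)>0$ and $R(\Psi_0)=\cN(0)$. Suppose that the linear map
\begin{equation}\label{lin}
\sD\times W^{2,p}\longrightarrow L^p,\qquad
(E,w)\longmapsto L_{\Psi_0}w+\cN'(0)w-R(E)
\end{equation}
is onto. Then there is a smooth positive $\Psi\in\Psi_0+\sD$ such that
$u=V(\Psi)$ satisfies $R(\Psi)-L_\Psi u=\cN(u)$.
\end{proposition}

\begin{proof}
The operator $L_{\Psi_0}+\cN'(0)$ is Fredholm. So \eqref{lin} is still onto when
$\sD$ is replaced by a suitable finite dimensional subspace $\sE$. Put
\[
\cT(\Psi,u)=(1-L_\Psi)^{-1}\big(u+\cN(u)-R(\Psi)\big).
\]
We must solve $u=\cT(\Psi,u)$ with $u=V(\Psi)$.

The map $\Gamma(E,v)=v-\cT(\Psi_0+E,v)$ is $C^1$ from a neighborhood of the
origin in $\sE\times C^0$ to $C^0$, and $\Gamma(0,0)=0$. For $y\in C^0$, the
equation $d\Gamma_{(0,0)}(E,y+w)=y$ is equivalent to
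\[
L_{\Psi_0}w+\cN'(0)w-R(E)=-y-\cN'(0)y .
\]
Hence $d\Gamma_{(0,0)}$ has a linear right inverse $S:y\mapsto(E,v)$ with
\[
\|E\|_{C^0}+\|v-y\|_{C^1}\leq C_1\|y\|_{C^0}.
\]
Let $r_0$ and $A$ be given by Proposition \ref{family}. Fix $r>0$ so small that
$(1+C_1)r\leq r_0$ and that, whenever $\|y\|_{C^0}\leq r$,
\begin{equation}\label{newton}
\|y-\Gamma(Sy)\|_{C^0}\leq r/2,\qquad
\|\cT(\Psi_0+E,v)\|_{W^{2,p}}\leq1 .
\end{equation}

Let $\eta$ and $M$ be constants, to be chosen in this order. For
$y\in\sK(r,M)$ and $(E,v)=Sy$ we have $v\in\sK(r_0,M+C_1r)$. Let $\Psi$ be the
form assigned to $(E,v)$ by Proposition \ref{family}, let $u=V(\Psi)$, and
define
\[
\Phi(y)=y-u+\cT(\Psi,u).
\]
The map $\Phi$ is continuous, since $\Psi$ and $u$ vary continuously in
$C^{1/2}$. We show that it preserves $\sK(r,M)$.

Put $w=\cT(\Psi_0+E,v)$ and $w'=\cT(\Psi,u)$; both lie in $C^{2,1/2}$. By (b),
we can write $\Psi-\Psi_0-E=\bp\gamma+\p\bar\gamma$ with $|\gamma|\leq2\eta$.
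Since $\rho-\ddb w$ is closed,
\begin{multline*}
(1-L_\Psi)(w'-w)\;\Omega=\big(u-v+\cN(u)-\cN(v)\big)\Omega\\
-n\,d\big[(\rho-\ddb w)\wedge(\gamma+\bar\gamma)\big].
\end{multline*}
By Lemma \ref{stamp}, (a), (b) and \eqref{newton}, we get
$\|w'-w\|_{C^0}\leq C_2\eta$, with $C_2$ independent of $\eta$ and $M$. Now
\[
\Phi(y)=\big(y-\Gamma(Sy)\big)+(v-u)+(w'-w).
\]
We fix $\eta\in(0,1)$ with $(1+C_2)\eta\leq r/2$, and conclude that
$|\Phi(y)|\leq r$.

Next write $\Phi(y)=(y-v)+(v-u)+w'$. By (c) and the Sobolev embedding,
$\|\Phi(y)\|_{C^1}\leq C_1r+\eta+C_3B$, where $C_3$ and $B$ are independent of
$M$. We take $M$ to be this number.

By Schauder's theorem, $\Phi$ has a fixed point. There
$u=\cT(\Psi,u)\in C^{2,1/2}$. Using \eqref{reg} and the linear equation for $u$
alternately, we see that $u$ and $\varphi$ are smooth.
\end{proof}

To apply this in positive degree we need the following result, which is proved
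in Section \ref{sec-bubble}.

\begin{proposition}\label{bubble}
Suppose that $\sF(\omega_0)>0$ and $\max f>0$. Then there are a smooth positive
$\Psi\in\omega_0^{n-1}+\sD$, a smooth volume form $\mu$ and a constant
$\lambda_0>0$ such that $n\Ric(\mu)\wedge\Psi=\lambda_0f\mu$, and such that
$\Ric(\mu)>0$ on a nonempty open subset of $\{f>0\}$.
\end{proposition}

\noindent\emph{The proof of Theorem \ref{main}.}
In each case we find a positive $\Psi_0\in\omega_0^{n-1}+\sD$ and a volume form
$\mu$ with $n\Ric(\mu)\wedge\Psi_0=f\mu$. For large $\lambda$, the reference
volume form $\Omega=\mu/\lambda$ then satisfies $V(\Psi_0)>0$ and
$R(\Psi_0)=\lambda f$. In cases (1) and (2) we take $\cN(u)=\lambda fe^u$. If
\eqref{lin} is onto, Proposition \ref{exact} and \eqref{scal} give a metric in
the class with $s=\lambda f$.

\smallskip
\emph{Case (1).} Take $\Psi_0$ and $\mu$ from Proposition \ref{bubble}, and
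multiply $\mu$ by $\lambda_0$. Let $W\subset\{f>0\}$ be a nonempty open set on
which $\rho=\Ric(\mu)>0$. The range of \eqref{lin} is closed, because it
contains the range of a Fredholm operator. Let $h$ annihilate it. Then $h$ is
smooth, and
\begin{equation}\label{coker}
n\ddb(h\Psi_0)+\lambda fh\,\Omega=0,\qquad
\int_Xh\,\rho\wedge E=0\quad\text{for all }E\in\sD .
\end{equation}
In setting (G), the second condition gives $\bp h\wedge\rho=0$, so $h$ is
locally constant on $W$. In setting (B) it gives $\p\bp h\wedge\rho=0$, so
$\p\bp h=0$ on $W$ because $n\geq3$. In either setting $\p\bp(h\Psi_0)=0$ on
$W$. The first equation in \eqref{coker} now shows that $h=0$ on $W$. A solution
of a second order elliptic equation with smooth real coefficients which vanishes
on an open subset of a connected manifold vanishes identically \cite{Ar}. Hence
$h\equiv0$, and \eqref{lin} is onto.

\smallskip
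\emph{Case (2).} Let $\Psi_0=\omega_0^{n-1}$. We use the sub- and supersolutions
of Kazdan--Warner \cite{KW1}. For the moment, form $L=L_{\Psi_0}$ and $R$ with
any reference volume form $\Omega'$. Solve $R(\Psi_0)-Lu_1=-c$ with $c$ a
positive constant, and put $f_1=fe^{u_1}$. Consider the equation
\[
-Lw-c=f_1e^w .
\]
Every sufficiently negative constant is a subsolution. Let $\bar f_1<0$ be the
mean of $f_1$, solve $-Lh=f_1-\bar f_1$, and put $a=c/|\bar f_1|$. Then $ah+a'$
is a supersolution as soon as the constant $a'$ satisfies $e^{ah+a'}\geq a$. So
there is a smooth solution $w$, and we take $\mu=e^{u_1+w}\Omega'$. Since
$f\leq0$ and $f\not\equiv0$, the operator $L_{\Psi_0}+\lambda f$ is invertible
by the strong maximum principle. Thus \eqref{lin} is onto.

\smallskip
\emph{Case (3).} Let $\Psi_0=\omega_0^{n-1}$. With any reference form $\Omega'$,
solve $L_{\Psi_0}u_1=R(\Psi_0)$ and take $\mu=e^{u_1}\Omega'$. This time we use
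$\cN(u)=\int_Xu\,\Omega$, for which $L_{\Psi_0}+\cN'(0)$ is invertible.
Proposition \ref{exact} gives a metric in the class for which $se^u=\cN(u)$ is
constant. Since the total scalar curvature is zero, $s\equiv0$.

\smallskip
Taking $f=1$, $-1$ or $0$ gives the statement about constant scalar
curvature. \qed

\medskip
\noindent\emph{The proof of Theorem \ref{table} and Corollary \ref{scalar}.}
We have $s(c\omega)=c^{-1}s(\omega)$ for constants $c>0$. So Theorem \ref{main}
gives the following. If $\sF$ takes a positive value on $\sW$, then $s(\sW)$
contains every $f$ with $\max f>0$. If it takes a negative value, then $s(\sW)$
contains every $f\leq0$ with $f\not\equiv0$. If it takes the value $0$, then
$0\in s(\sW)$. Conversely, if $\sF(\omega)>0$ then $s(\omega)$ is positive
somewhere, and a constant $s(\omega)$ has the sign of $\sF(\omega)$.

Together with \eqref{yang}, this identifies the constants in $s(\sW)$ and proves
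the ``if'' parts of (1)--(4). The four cases in \eqref{yang} are exhaustive, and
the four descriptions of $s(\sW)$ are mutually exclusive. So the ``only if''
parts and the corollary follow. \qed

\medskip
\noindent\emph{The proof of Corollary \ref{uniruled}.}
A balanced metric with $s\equiv1$ is a Gauduchon metric with $\sF>0$, so $K_X$
is not pseudo-effective by \eqref{yang}. A compact K\"ahler manifold whose
canonical bundle is not pseudo-effective is uniruled, by \cite{BDPP} in the
projective case and by Ou \cite[Theorem~1.1]{Ou} in general.

Conversely, let $X$ be uniruled. We recall the usual construction of a free
rational curve (cf.\ \cite[II.3]{Ko}). The space $\mathcal H$ of nonconstant
holomorphic maps $\P^1\to X$ is a countable union of complex manifolds, and the
evaluation map $\mathrm{ev}:\mathcal H\times\P^1\to X$ is onto. By Sard's
theorem, $\phi^*T_X$ is generated by global sections at some point of $\P^1$,
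for some $\phi\in\mathcal H$. It is then globally generated, has degree at least
$2$, and has $H^1=0$. So $\phi$ has a smooth connected neighborhood
$\mathcal H_0$ such that $\mathrm{ev}$ is a submersion on
$\mathcal H_0\times\P^1$.

Let $\nu\geq0$ be a nonzero smooth form of top degree with compact support in
$\mathcal H_0$. Then $\Theta=\mathrm{ev}_*\mathrm{pr}_1^*\nu$ is a smooth closed
semipositive $(n-1,n-1)$-form, and
\[
\int_X\rho\wedge\Theta=2\pi\deg(\phi^*T_X)\int\nu>0 .
\]
If $\omega_1$ is a K\"ahler metric and $\eps>0$ is small, then
$\Theta+\eps\omega_1^{n-1}$ defines a balanced metric with $\sF>0$. Apply
Theorem \ref{main} and rescale. \qed

\section{Classes with positive total scalar curvature}\label{sec-bubble}

This section contains the proof of Proposition \ref{bubble}. A Fubini--Study
bubble in a ball of radius $r$ carries a total scalar curvature of order
$r^{2n-2}$. We therefore distribute $\sF(\omega_0)$ over many small balls. We
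write $\beta=\ddb|z|^2$.

\medskip
\noindent\emph{Step 1. Making the metric Euclidean on a ball.}
Choose coordinates centered at a point where $f>0$, with $\omega_0=\beta$ at the
origin. In the coordinate $\zeta=z/\varrho$, the forms
$\varrho^{2-2n}(\omega_0^{n-1}-\beta^{n-1})$ tend smoothly to $0$ on
$\{|\zeta|<3\}$ as $\varrho\to0$. By Lemma \ref{local} they have primitives
which tend to $0$. Multiply the primitives by a fixed cutoff function equal to
$1$ on $\{|\zeta|\leq1\}$, and subtract the resulting exact forms. For small
$\varrho$ we obtain a positive $\Psi_1\in\omega_0^{n-1}+\sD$ which equals
$\beta^{n-1}$ on a ball $U\subset\{f>0\}$. Fix a volume form $\Omega$ equal to
$\beta^n$ on $U$. Then $\rho=0$ and $L_{\Psi_1}=\sum\p_j\bp_j$ on $U$.

\medskip
\noindent\emph{Step 2. A Green function which is radial near its poles.}
Divide a fixed cube $Q\Subset U$ into $N$ equal cubes of side $d$, with centers
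$z_1,\dots,z_N$. Let $\Gamma_j=|z-z_j|^{2-2n}/(n-1)$. Then
$(L_{\Psi_1}\Gamma_j)\Omega$ is $-c_n$ times the Dirac mass at $z_j$, where
$c_n>0$. Define $M$, $r$ and $b$ by
\[
c_nNM=\sF(\omega_0),\qquad M=(n+1)b^{n-1},\qquad b=r^2/8 .
\]
As $N\to\infty$, $M$ is comparable to $d^{2n}$ and $r$ to $d^{n/(n-1)}$. In
particular $r=o(d)$.

Let $\chi\in C_c^\infty(U)$ equal $1$ near $\bar Q$. The smooth part of
$L_{\Psi_1}(M\chi\sum\Gamma_j)$ has integral $\sF(\omega_0)$, and it is bounded
in every $C^l$ uniformly in $N$. Hence there is a smooth function $H_1$, also
uniformly bounded in every $C^l$, such that $H=M\chi\sum\Gamma_j+H_1$ solves
$L_{\Psi_1}H=R(\Psi_1)$ away from the points $z_j$. On $\{|z-z_j|<d/2\}$ the
function $h_j=H-M\Gamma_j$ is harmonic, and
\[
|\nabla h_j|\leq C+Cd^{2n}\sum_{i\neq j}|z-z_i|^{1-2n}\leq C .
\]
So in the coordinate $\zeta=(z-z_j)/r$, on $\{|\zeta|<3\}$,
\[
H=c'_n|\zeta|^{2-2n}+h_j(z_j)+h .
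\]
Here $c'_n>0$ depends only on $n$, and $h$ is harmonic and tends smoothly to $0$
as $N\to\infty$, uniformly in $j$.

We now remove $h$ near the pole. For this computation we use the coordinate
$\zeta$ and its Euclidean form $\beta$. Let $\tau$ be a fixed cutoff function,
equal to $1$ near $\{|\zeta|\leq1\}$ and supported in $\{|\zeta|<2\}$. The form
$h\beta^{n-1}$ is $\p\bp$-closed. By Lemma \ref{local},
$h\beta^{n-1}=\bp\gamma+\p\bar\gamma$ with $\gamma\to0$. The form
\[
\Theta=\tau h\beta^{n-1}-\bp(\tau\gamma)-\p(\tau\bar\gamma)
\]
tends smoothly to $0$ and is supported in $\{1<|\zeta|<2\}$. Away from the pole,
$\varpi=-\ddb(H-\tau h)$ satisfies $\varpi\wedge\beta^{n-1}=\ddb\Theta$. On
$\{1\leq|\zeta|\leq2\}$ it converges smoothly to $-c'_n\ddb|\zeta|^{2-2n}$,
which is nondegenerate. Lemma \ref{division} gives $E\in\sD$, supported in this
annulus and tending to $0$, with $\varpi\wedge(\beta^{n-1}+E)=0$.

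Fix a large $N$, do this for every $j$, and again write $H$ for the modified
function. We obtain a positive $\Psi_2\in\Psi_1+\sD$ such that
\begin{equation}\label{green}
\begin{gathered}
L_{\Psi_2}H=R(\Psi_2)\quad\text{on }X\setminus\{z_1,\dots,z_N\},\\
\Psi_2=\beta^{n-1}\ \text{ and }\ H=M\Gamma_j+\mathrm{const}
\quad\text{on }B_j=\{|z-z_j|<r\}.
\end{gathered}
\end{equation}
All these objects are now fixed. The constants below may depend on them, but not
on the new small parameter $\delta$. Put $T=|\log\delta|$.

\medskip
\noindent\emph{Step 3. Inserting the bubbles.}
On $B_j$ let $q=|z-z_j|^2$ and $t=\log q$, and let a prime denote $d/dt$. For a
radial function $w$ we have $\ddb w=w'\ddb t+w''\sq\p t\wedge\bp t$, and
$(\ddb t)^n=0$. Consequently, if $\Phi(t)$ has $y=\Phi'>0$ and $y'>0$, then
$\Psi=(\ddb\Phi)^{n-1}$ is positive and
\begin{equation}\label{radial}
L_\Psi w=q^{-n}\,(y^{n-1}w')'\qquad\text{for radial }w.
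\end{equation}

Let $\theta(q)$ be a smooth nondecreasing function, equal to $0$ for
$q\leq r^2/4$ and to $1$ for $q\geq r^2/2$. For numbers $\delta_j$ comparable to
$\delta$, which will be chosen in a moment, put
\[
x=\frac q{q+\delta_j^2},\qquad y=(1-\theta)bx+\theta q .
\]
Since $q>b$ wherever $\theta>0$, we have $y\geq bx$ and $y'>0$. Let $\Phi'=y$,
with $\Phi=q$ for $q\geq r^2/2$. For $q\leq r^2/4$ we have
$\Phi=b\log(q+\delta_j^2)+\mathrm{const}$. Define $\Psi=(\ddb\Phi)^{n-1}$ on
each $B_j$ and $\Psi=\Psi_2$ elsewhere. This is a smooth positive form. It lies
in $\Psi_2+\sD$, because $\Phi-q$ has compact support in $B_j$.

Let $X'$ be the complement of the closed balls $\{q\leq r^2/2\}$. Define $u_0=H$
on $X'$, and extend it radially into each ball by
\[
-y^{n-1}u_0'=M\big((1-\theta)x^n+\theta\big).
\]
This agrees with \eqref{green} for $q\geq r^2/2$. For $q\leq r^2/4$ it gives
\[
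u_0=c_j+O(\delta_j^2)-(n+1)\log(q+\delta_j^2),
\]
where $c_j$ is independent of $\delta_j$ and the term $O(\delta_j^2)$ is
constant in $z$. So $u_0$ is smooth on $X$. Put
\[
g=R(\Psi)-L_\Psi u_0,\qquad F=\delta^2fe^{u_0},\qquad
\delta_j^2=\frac{f(z_j)e^{c_j}}{nM}\,\delta^2 .
\]
Then $\int_Xg\,\Omega=\sF(\omega_0)$. By \eqref{radial}, on $\{q\leq r^2/4\}$,
\begin{equation}\label{Fg}
g=\frac{nM\delta_j^2}{(q+\delta_j^2)^{n+1}},\qquad
\frac Fg=\big(1+O(\delta^2)\big)\frac f{f(z_j)} .
\end{equation}
Outside these smaller balls, $F$ and $g$ are both $O(\delta^2)$.

Let $\eta$ be a smooth function which vanishes on the balls
$\{|z-z_j|\leq T^2\delta_j\}$ and equals $1$ outside the balls
$\{|z-z_j|<2T^2\delta_j\}$. We obtain it by rescaling a fixed cutoff function
with values in $[0,1]$. Define a weight by
$\wt=\delta(q+\delta^2)^{-n-1/2}$ on each $B_j$ and $\wt=\delta$ elsewhere. The
formulas above give
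\begin{equation}\label{weights}
\int_X\wt\,\Omega\leq C,\quad|F|\leq C\wt,\quad|F-g|\leq C\delta\wt,\quad
\eta|F|\leq CT^{-2}\wt .
\end{equation}

\medskip
\noindent\emph{Step 4. Solving the equation with a cut-off nonlinearity.}

\smallskip
\noindent\emph{Claim.} If $G$ is continuous, $|G|\leq\wt$ and $-L_\Psi w=G$,
then $\operatorname{osc}w\leq CT$.

Let $Z$ be the radial solution of $-L_\Psi Z=\wt$ in $B_j$ with zero boundary
values. By \eqref{radial},
\[
0\leq-y^{n-1}Z'=\int_0^q\tilde q^{\,n-1}\wt(\tilde q)\,d\tilde q\leq Cx^n .
\]
Hence $0\leq-Z'\leq Cx$, and $0\leq Z\leq CT$. Let $w_j$ solve $-L_\Psi w_j=G$
in $B_j$ with zero boundary values. The maximum principle gives
$|w_j|\leq Z\leq CT$.

Let $\tau_j\in C_c^\infty(B_j)$ be fixed functions equal to $1$ on
$\{q\leq2r^2/3\}$. Put $\tilde w=w-\sum\tau_jw_j$ and
$\tilde G=-L_\Psi\tilde w$. Then $\tilde G$ vanishes on the balls
$\{q\leq2r^2/3\}$. On the connected open set $X'$ the form $\Psi=\Psi_2$ does
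not depend on $\delta$, so interior gradient estimates for $w_j$ give
$|\tilde G|\leq CT$. Subtract a constant so that $\tilde w$ has mean zero on
$X'$. By \eqref{energy} and the Poincar\'e inequality on $X'$,
\[
\|\tilde w\|_{L^2(X')}^2\leq C\|\nabla\tilde w\|_{L^2(X')}^2
\leq C\int_X\tilde G\tilde w\,\Omega\leq CT\|\tilde w\|_{L^2(X')}.
\]
Interior estimates now give $|\tilde w|\leq CT$ outside the balls
$\{q<3r^2/5\}$. The maximum principle gives the same bound inside them. This
proves the claim.

\smallskip
For $w\in C^0(X)$ with $|w|\leq\delta^{1/2}$, put
\[
\kappa(w)=\frac{\sF(\omega_0)}{\int_XFe^{\eta w}\,\Omega},\qquad
G(w)=\kappa(w)Fe^{\eta w}-g .
\]
Then $G(w)$ has integral zero. By \eqref{weights},
\[
|\kappa(w)-1|\leq C(\delta+T^{-2}\delta^{1/2}),\qquad
|G(w)|\leq C(\delta+T^{-2}\delta^{1/2})\,\wt .
\]
Let $\hat w$ be the solution of $-L_\Psi\hat w=G(w)$ which vanishes at a fixed
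point of $X$. By the claim,
$|\hat w|\leq CT(\delta+T^{-2}\delta^{1/2})\leq\delta^{1/2}$ for small $\delta$.
For fixed $\delta$, the map $w\mapsto\hat w$ is continuous and compact, so it
has a fixed point $w$. This function is smooth by elliptic regularity. With
$\kappa=\kappa(w)$, $\lambda_0=\kappa\delta^2$ and $\mu=e^{u_0+\eta w}\Omega$,
we have
\begin{equation}\label{almost}
n\big(\rho-\ddb(u_0+w)\big)\wedge\Psi=\lambda_0f\mu .
\end{equation}

\medskip
\noindent\emph{Step 5. Correcting the form in the cores.}
The form in parentheses in \eqref{almost} differs from $\Ric(\mu)$ only where
$\eta\neq1$. Use the coordinate $\zeta=(z-z_j)/\delta_j$, and let
$\FS=\ddb\log(1+|\zeta|^2)$. On $\{|\zeta|\leq4T^2\}$ we have
$\Psi=(b\,\FS)^{n-1}$ and $\rho-\ddb u_0=(n+1)\FS$. Dividing the equation for
$w$ by $g$ gives
\[
-\operatorname{tr}_{\FS}\ddb w=n(n+1)\Big(\kappa\frac Fg\,e^{\eta w}-1\Big).
\]
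Here $w$ and $\kappa-1$ are $O(\delta^{1/2})$. By \eqref{Fg}, the function
$F/g-1$ and its $\zeta$-derivatives are $O(T^2\delta)$. Apply the interior
$W^{2,p}$ and Schauder estimates on geodesic balls of $(\P^n,\FS)$ whose radius
is a small multiple of $T^{-2}$. Rescaling these balls, and passing between
$\FS$ and the Euclidean metric in $\zeta$, costs only powers of $T$. Thus
\[
\|w\|_{C^4(\{|\zeta|\leq2T^2\})}\leq T^C\delta^{1/2}.
\]
Since $T^C\delta^{1/2}\to0$ for every $C$, the form
$\Ric(\mu)=(n+1)\FS-\ddb(\eta w)$ is at least $\FS$ on $\{|\zeta|\leq2T^2\}$
when $\delta$ is small.

The function $\psi=(1-\eta)w$ is supported in these cores, where $d\Psi=0$. So
\eqref{almost} can be written as
\[
n\Ric(\mu)\wedge\Psi=\lambda_0f\mu+n\ddb(\psi\Psi).
\]
Lemma \ref{division} gives $E\in\sD$, supported in the cores, with
$\Ric(\mu)\wedge E=-\ddb(\psi\Psi)$. In the coordinate $\zeta$ it satisfies
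$|E|\leq T^C\delta^{1/2}$, while the eigenvalues of $\Psi$ on the cores are at
least $T^{-C}$. Hence $\Psi+E>0$ for small $\delta$, and
$n\Ric(\mu)\wedge(\Psi+E)=\lambda_0f\mu$. Finally, $\Ric(\mu)>0$ and $f>0$ on
the cores. This proves Proposition \ref{bubble}. \qed

\section{Some open problems}

When $K_X$ is pseudo-effective, a Gauduchon scalar curvature satisfies a
constraint beyond its sign. Choose a quasi-plurisubharmonic function $\phi$ with
$\ddb\phi\geq\Ric(\Omega)$, and let $\mu_\phi=e^\phi\Omega$.

\begin{proposition}\label{obstruction}
If $K_X$ is pseudo-effective, then $\int_Xs(\omega)\,\mu_\phi\leq0$ for every
Gauduchon metric $\omega$. In particular, some functions which are negative
somewhere do not lie in $s(\sW)$.
\end{proposition}

\begin{proof}
Write $\mu_\phi=e^\psi\omega^n$, so that $\ddb\psi\geq\Ric(\omega)$. Local
regularization by convolution gives $\ddb e^\psi\geq e^\psi\Ric(\omega)$ as
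currents. Wedge with $\omega^{n-1}$, integrate, and use $\p\bp\omega^{n-1}=0$.
For the last assertion, take a function which equals $1$ outside a small ball
and is bounded below by $-1$.
\end{proof}

\begin{problem}
Determine $s(\sW)$ in cases (3) and (4) of Theorem \ref{table}. In case (4), let
$\Ric(\Omega)=0$. By \eqref{scal} and \eqref{energy} with $\chi(u)=e^{-u}$, a
nonzero $f\in s(\sW)$ satisfies $\int_Xf\,\Omega<0$. It must also change sign.
Are these two conditions sufficient?
\end{problem}

\begin{problem}
The metrics of Theorem \ref{main} have small volume. Is there a natural way to
single out one metric of constant Chern scalar curvature in a given class, for
instance by maximizing the volume?
\end{problem}

\section{Examples}

\begin{example}\label{blowup}
Let $X$ be the blow-up of $\P^n$ at a point. Its automorphism group is not
reductive, so by the Matsushima--Lichnerowicz theorem it has no K\"ahler metric
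of constant scalar curvature. If $n\geq3$, Theorem \ref{main} gives a balanced
metric of constant Chern scalar curvature in the class $[\omega_0^{n-1}]$ of
every K\"ahler metric $\omega_0$. If $n=2$, balanced metrics are K\"ahler. So
the balanced statement fails for surfaces.
\end{example}

\begin{example}
The standard Hopf manifold has a metric whose Chern--Ricci form is semipositive
and nonzero, so it lies in case (2) of Theorem \ref{table}. The Chern scalar
curvatures of its Gauduchon metrics are exactly the functions which are positive
somewhere.
\end{example}

\begin{example}
The counterexample of \cite{CW} is a Gauduchon metric on a Hopf surface whose
conformal class contains no metric of constant Chern scalar curvature. By
Theorem \ref{main}, its Aeppli class contains one.
\end{example}

\end{document}
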